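\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\RP{\mathbb{RP}}
\newcommand\lw{\mathsf{w}}
\newcommand\lx{\mathsf{x}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{Tmain}{Theorem \ref{T:main}}
\newtheorem*{Cbundle}{Corollary \ref{C:bundle}}
\newtheorem*{Tsharp}{Theorem \ref{T:sharp}}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

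\title{The flyping theorem in 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a reduced, cellular alternating diagram of a link $L$ on a closed surface of genus $g$ with irreducible complement in an orientable 3-manifold. Suppose that every compressing curve for the surface meets $D$ more than $8g$ times. We prove that $L$ has no alternating diagram of smaller genus, and that its reduced alternating diagrams on all surfaces of genus $g$ are related to $D$ by flypes and isotopy. The bound $8g$ is best possible for every $g\geq1$. The link need not be prime, and the surface may be one-sided. The proof uses no earlier flyping theorem, and it contains those of Menasco--Thistlethwaite and Kindred as special cases.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Tait's flyping conjecture \cite{tait} says that a prime alternating link in $S^3$ determines its reduced alternating diagram up to flypes. Menasco--Thistlethwaite proved it by combining polynomial invariants with a study of checkerboard surfaces \cite{mt}; Schrijver treated the well-connected case \cite{sch}. After Greene and Howie characterized alternating links by their spanning surfaces \cite{greene,howie}, Kindred found a proof that avoids polynomials \cite{flyping}.

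Alternating diagrams also make sense on other surfaces. In a thickened orientable surface $\Sigma\times I$, Boden--Karimi--Sikora proved Tait's conjectures on crossing number and writhe \cite{bks}. Building on work of Boden--Karimi \cite{bk}, Kindred then proved the flyping theorem there for locally prime, cellular alternating diagrams \cite{virtual}. This is the closest earlier result to ours. For the crossing number of alternating links in $\RP^3$, see \cite{drob,bs}. A much broader setting is that of the {\it weakly generalized alternating} diagrams of Howie--Purcell \cite{hp} and Purcell--Su \cite{ps}. Here $D$ lies on a possibly compressible surface $\Sigma$ in an orientable 3-manifold $M$, and one requires $r(D)\geq4$, where the {\it representativity} $r(D)$ is the least number of times that a compressing curve meets $D$.

In this generality, a flyping theorem has to recover the surface as well as the diagram. We find the exact lower bound on $r(D)$ which guarantees that this is possible. Let $g$ be the genus of a boundary component of a regular neighborhood of $\Sigma$. This is the genus of $\Sigma$ when $\Sigma$ is orientable.\footnote{The remaining terms are defined in \textsection\ref{S:diagrams}. All projection surfaces are closed and connected.}

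\begin{Tmain}
Let $D\subset\Sigma$ be a reduced, cellular alternating diagram of a link $L\subset M$, with $M\setminus\Sigma$ irreducible and $r(D)>8g$. Let $D'$ be any alternating diagram of $L$ on any surface $\Sigma'\subset M$.
\begin{enumerate}[label=(\Alph*)]
\item We have $\chi(\Sigma')\leq\chi(\Sigma)$.
\item If $\chi(\Sigma')=\chi(\Sigma)$, then $\Sigma'$ is isotopic to $\Sigma$.
\item If moreover $D'$ is reduced, then $D$ and $D'$ are related by flypes and an isotopy of $(M,L)$.
\end{enumerate}
\end{Tmain}

When there are no compressing disks, $r(D)=\infty$. This case already extends the main theorem of \cite{virtual} to composite links and to nonorientable surfaces:

\begin{Cbundle}
Let $(M,\Sigma)$ be $(S^3,S^2)$, $(\RP^3,\RP^2)$, or the orientable $I$-bundle over a surface $\Sigma$ with $\chi(\Sigma)\leq0$. Two reduced, cellular alternating diagrams on $\Sigma$ represent isotopic links in $M$ if and only if they are related by flypes and isotopy on $\Sigma$.
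\end{Cbundle}

One might hope that $r(D)\geq4$, or some other constant bound, is enough. This is false, and in fact $8g$ cannot be lowered at all:

\begin{Tsharp}
For every $g\geq1$, and for both two-sided and one-sided $\Sigma$, Theorem \ref{T:main}(C) fails for some locally prime $D$ with $r(D)=8g$. If $g=1$ or $g$ is even, one can take $D$ and $D'$ both to be locally prime and cellular, on two-sided surfaces, with $r(D)=r(D')=8g$. For $g=1$ these surfaces can be Heegaard tori in $S^3$.
\end{Tsharp}

Three ideas in the proof come from earlier work. From Kindred \cite{flyping,virtual} we take the plan of changing one checkerboard surface by flypes that preserve the other, and then exchanging the colors. Comparing surfaces through their Euler characteristics and slopes, as in \eqref{E:howie}, goes back to Greene and Howie \cite{greene,howie}; Ito used it to bound the genus of projection surfaces \cite{ito}. Studying a surface through the curves it cuts on either side of the projection surface is Menasco's method \cite{men}, extended in \cite{hp,ps}. Our two theorems are also analogous to results on graphs embedded with large representativity \cite{rv,arch}.

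The arguments of \cite{flyping,virtual} rest on definiteness of the Gordon--Litherland pairing, which is not available here. We replace it with a count. A competing spanning surface cuts $\partial\nu\Sigma$ into regions, and cuts the black faces into pieces. After suitable flypes, each region that lies in a disk contains at least two pieces, while the boundary length of any other region is bounded in terms of its number of pieces. An Euler characteristic computation then produces a short compressing curve.

Section \ref{S:back} translates diagrams and flypes into arc systems on the white surface. Section \ref{S:main} proves Theorem \ref{T:main}, and \textsection\ref{S:sharp} constructs the examples.

\section{Links and spanning surfaces in 3-manifolds}\label{S:back}

\begin{convention}
$M$ is a compact oriented 3-manifold, and $\Sigma$ is a closed connected surface in its interior. We write $\nu Y$ for a closed regular neighborhood of $Y$ and $|Y|$ for the number of components of $Y$. The surface $\wt\Sigma=\partial\nu\Sigma$ double covers $\Sigma$, and $g$ is the genus of a component of $\wt\Sigma$.
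\end{convention}

\subsection{Alternating diagrams}\label{S:diagrams}

A link $L\subset\nu\Sigma$ in general position projects to a diagram $D\subset\Sigma$. The orientation of $M$ distinguishes the two $A$-corners at each crossing from the two $B$-corners. Call $D$ {\bf alternating} if its faces are checkerboard colored so that all $A$-corners are black. Call $D$ {\bf cellular} if it has a crossing and all its faces are disks. For cellular diagrams, ``alternating'' has its usual meaning.

A crossing is {\bf nugatory} if some circle that bounds a disk in $\Sigma$ crosses $D$ there and nowhere else.\footnote{Such crossings are called {\it removably nugatory} in \cite{virtual}.} It is {\bf black-} or {\bf white-nugatory} according to the color of the face that contains the circle. A diagram is {\bf reduced} if it has no nugatory crossings. For $\Sigma\neq S^2$, it is {\bf locally prime} if every disk in $\Sigma$ whose boundary meets $D$ in two generic points contains just an embedded arc of $D$. Locally prime diagrams are reduced.

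For a closed curve $\eta\subset\nu\Sigma$, let $\ell(\eta)$ be the least number of intersections with $D$ of a generic curve in $\Sigma$ homotopic to $\eta$. Extend $\ell$ additively to multicurves.

\begin{definition}
The {\bf representativity} $r(D)$ is the minimum of $\ell(\eta)$ over all essential circles $\eta\subset\wt\Sigma$ that bound disks in $M\setminus\operatorname{int}\nu\Sigma$. If there are none, $r(D)=\infty$.\footnote{This agrees with \cite{hp,ps}, which use embedded curves in $\wt\Sigma$. A non-embedded curve that is homotopic to an embedded one has an embedded monogon or bigon \cite{hs}, and removing this adds no intersections with the lifted diagram.}
\end{definition}

A {\bf spanning surface} for $L$ is a compact surface $F$, possibly disconnected or nonorientable, with $\partial F=L$ and no closed components. We usually view $F$ in the link exterior, with $\partial F$ crossing each meridian once. Relative to a fixed framing, $F$ has an integer slope $s_i(F)$ on each component $L_i$. Put
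\[s(F)=\sum_is_i(F),\qquad e_\pm(F)=\chi(F)\pm\tfrac12s(F).\]

An alternating diagram has black and white checkerboard surfaces $B$ and $W$. They meet in one {\bf crossing arc} for each crossing, and all points of $\partial B\cap\partial W$ have the same sign. We take this sign to be positive, so that $s(B)-s(W)=2|B\cap W|$. Since $\chi(\Sigma)=\chi(B)+\chi(W)+|B\cap W|$, we have
\begin{equation}\label{E:howie}
\chi(\Sigma)=e_+(B)+e_-(W).
\end{equation}
Reversing the orientation of $M$ exchanges the colors, and exchanges $e_+$ with $e_-$.

Collapsing the crossing arcs of $B\cup W$ recovers $(\Sigma,D)$. We call two diagrams of $L$ {\bf isotopic} if an isotopy of $(M,L)$ carries one pair of checkerboard surfaces to the other.

\subsection{Flypes and twists}\label{S:moves}

Suppose that the boundary of a disk in $\Sigma$ crosses $D$ at one crossing and two other points. The associated {\bf flype} turns over the tangle in the disk, so that this crossing disappears and a new one appears between the other two points. This is realized by an isotopy of $M$ supported in $\nu\Sigma$. Pulling back by that isotopy, we regard the result as another diagram of $L$ itself.

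Let $D$ be cellular and alternating, and let $A=B\cap W$. Its black Tait graph $\Gamma\subset\Sigma$ has a vertex in each black face and an edge through each crossing. Each component of $\partial W\setminus\partial A$ borders one black face. Hence a path $c$ in $W$ with ends on $\partial W\setminus\partial A$ extends to a path between vertices of $\Gamma$. Write $[c]$ for its homotopy class in $\nu\Sigma$, relative to endpoints. We write $[c]=1$, and call $c$ {\bf trivial}, if this is the class of a constant path.

For an arc $a$ of $A$, let $[a]$ be the class of its edge in $\Gamma$, with either orientation. Both pushoffs of $a$ in $W$ have class $[a]^{\pm1}$, as does a short path in $\partial W$ across an endpoint of $a$. The crossing is black-nugatory if and only if $[a]=1$. A {\bf chord} is a properly embedded arc in $W$ that is disjoint from $A$.

\begin{lemma}\label{L:moves}
Let $c$ be a chord.
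\begin{enumerate}[label=(\Alph*)]
\item If $[c]=[a]^{\pm1}\neq1$ for an arc $a$ of $A$, then a flype changes $D$ to an alternating diagram with white surface $W$ and crossing arcs $(A\setminus a)\cup c$.
\item If $[c]=1$, then turning over a disk changes $D$ to an alternating diagram with white surface $W$ and crossing arcs $A\cup c$. The new crossing is black-nugatory.
\end{enumerate}
\end{lemma}

We call the move in (B), and its analog for the other color, a {\bf twist}.

\begin{proof}
(A) The edge of $a$ and the extension of $c$ form a nullhomotopic closed curve $\kappa\subset\Sigma$. It is embedded unless both are essential loops at one vertex $v$. In that case we claim that $\kappa$ can be made embedded by a perturbation near $v$. If $\Sigma=\RP^2$, the two loops cut $\Sigma$ into two disks, and we take $\kappa$ to be the boundary of either. Otherwise $\pi_1\Sigma$ is torsion-free. A lift $\wh\kappa$ to the universal cover is a Jordan curve through two lifts $\wh v$ and $h\wh v$ of $v$. Since $h^2\neq1$, the Jordan curves $\wh\kappa$ and $h^{-1}\wh\kappa$ meet only at $\wh v$. So they do not cross there, which proves the claim.

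Thus $\kappa$ bounds a disk. The part of $W$ over this disk is joined to the rest of $W$ by two bands, with cocores $a$ and $c$. The flype rotates this part about an axis through both bands. This transfers the half-twist from the first band to the second, and carries $W$ to the new white surface (cf.\ \cite{flyping}).

(B) The extension of $c$ is a nullhomotopic circle, so it bounds a disk. Now there is just one band, with cocore $c$, and we rotate so as to give it a half-twist of the same handedness as the crossing bands.
\end{proof}

\begin{obs}\label{O:invariance}
Flypes and twists preserve cellularity and $r(D)$. They also preserve which sets of old edges form cycles in the lift of either Tait graph to the universal cover of $\Sigma$. In particular, they preserve whether an old crossing is black-nugatory or white-nugatory. The moves of Lemma \ref{L:moves} preserve the number $\chi(\Sigma)-\chi(W)$ of black faces.
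\end{obs}

Here we identify the crossing that a flype removes with the one it creates.

\begin{proof}
The move takes place in a disk $E$ whose boundary meets $D$ in two or four points. The faces of $E\setminus D$ remain disks, and the move does not change which arcs of $\partial E\setminus D$ lie on a common face of $E\setminus D$. So cellularity is preserved. A shortest path in $E$ between two of these arcs meets $D$ in $0$, $1$, or $2$ points, according to whether they lie on a common face, have different colors, or neither. So $\ell$ is preserved.

On a lifted Tait graph, in each lift of $E$, a flype turns over a two-terminal subgraph and moves an edge that is in parallel or in series with it to its other side. A twist turns over a subgraph attached at one vertex, and adds a loop or a bridge. Neither operation changes the cycles among the old edges.
\end{proof}

\subsection{Curves around the white surface}\label{S:alpha}

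Let $N$ be a regular neighborhood of $W\cup L$, viewed as an interval bundle over $W$. Put $S=\partial N$ and $H=M\setminus\operatorname{int}N$. The surface $S$ is the union of a double cover $\wt W$ of $W$ and the annuli $\partial W\times[0,1]$. We identify these annuli with $\partial\nu L$ cut along $\partial W$, so that their vertical fibers are the meridians.

Choose coordinates $(u,t)$ on the annuli so that a longitude crossing $\partial W$ positively rises as $u$ increases. These coordinates are all compatible with one orientation of $S$, which we use to define left and right. We are free to replace $(u,t)$ with $(-u,1-t)$.

\begin{definition}\label{D:alpha}
Let $A'\subset W$ be a compact, properly embedded 1-manifold. The multicurve $\alpha(A')\subset S$ consists of:
\begin{itemize}
\item the preimage of $A'$ in $\wt W$;
\item the diagonal from $(y,0)$ to $(y',1)$ over each interval $[y,y']\subset\partial W$ between consecutive points of $\partial A'$; and
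\item the core of the annulus over each component of $\partial W$ that misses $\partial A'$.
\end{itemize}
\end{definition}

Suppose that a spanning surface $F$ is transverse to $W$ and that all points of $\partial F\cap\partial W$ are positive. Then $F\cap W$ contains $\frac12(s(F)-s(W))$ arcs, and so
\begin{equation}\label{E:cut}
\partial(F\cap H)=\alpha(F\cap W),\qquad\chi(F\cap H)=e_+(F)-\tfrac12s(W).
\end{equation}
In particular, $\Delta=B\cap H$ consists of one disk for each black face, and $\partial\Delta=\alpha(A)$. We identify $\nu\Sigma$ with $N\cup\nu\Delta$. Thus $\wt\Sigma$ is obtained by cutting $S$ along $\alpha(A)$ and gluing in two copies of $\Delta$.

\begin{obs}\label{O:untwist}
Let $a$ be an arc of $A'$. Form $W^*\subset N$ by removing from $W$, along $a$, a half-twist of the same handedness as the crossing bands. Then $N$ is also an interval bundle over $W^*$, and $\alpha(A')$ is isotopic in $S$ to the multicurve $\alpha(A'\setminus a)$ defined using $W^*$.
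\end{obs}

\begin{proof}
Near $a$, the surface $S$ is a tube. The multicurve $\alpha(A')$ runs along this tube in two strands, each making a half-turn relative to the edges of $W$. These strands follow the edges of $W^*$.
\end{proof}

\begin{obs}\label{O:disks}
If $M\setminus\Sigma$ is irreducible, then so is $H$. In that case, suppose that $F\cap W=A$, with all endpoints positive, and that $F\cap H$ consists of disks. Then an isotopy of $M$ that preserves $W$ carries $F$ to $B$.
\end{obs}

\begin{proof}
The manifold $H$ is obtained from $M\setminus\operatorname{int}\nu\Sigma$ by attaching 1-handles, so it is irreducible. We may assume that $F$ and $B$ agree in $N$. Two systems of disks with the same boundary in an irreducible manifold are isotopic relative to the boundary.
\end{proof}

\section{The flyping theorem in 3-manifolds}\label{S:main}

Most of the work lies in the following statement, which we prove in \textsection\textsection\ref{S:setup}--\ref{S:count}.

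\begin{prop}\label{P:key}
Let $D$ be a cellular alternating diagram with $n$ black faces, no black-nugatory crossings, and $r(D)>8g$. Let $A'\subset W$ be a compact, properly embedded 1-manifold, no circle of which bounds a disk in $W$. Suppose that $\alpha(A')$ bounds a compact surface $G\subset H$ with no closed components and $\chi(G)\geq n$.

Then the moves of Lemma \ref{L:moves}, together with isotopies preserving $W$, change $D$ to a diagram whose system of crossing arcs is $A'$. Consequently $|\alpha(A')|=n$, and $G$ consists of $n$ disks.
\end{prop}

\subsection{A minimal diagram}\label{S:setup}

Consider the diagrams that these moves produce from $D$ and that have the following two properties:
\begin{itemize}
\item each crossing arc either is a component of $A'$, in which case we call it {\bf shared}, or is transverse to $A'$ and has no endpoint in common with it;
\item the arc of each black-nugatory crossing is shared.
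\end{itemize}
A perturbation of $D$ is one such diagram. Let $A_0$ and $A_0'$ be what remains of $A$ and $A'$ after deleting the shared arcs. For a path $c$ transverse to $A'$, let $i(c)$ be its number of intersections with $A'$. Choose a diagram that lexicographically minimizes
\[\Big(\sum_{a\in A_0}i(a),\ |A_0'|\Big),\]
and call it $D$ from now on. By Observation \ref{O:invariance}, $n$ and $r(D)$ are unchanged. The same observation and Lemma \ref{L:moves} give:
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} If $a\in A_0$, then $[a]\neq1$.
\item\label{M2} If $a\in A_0$ and $c$ is a chord transverse to $A'$ with $[c]=[a]^{\pm1}$, then $i(c)\geq i(a)$.
\item\label{M3} If an arc $c$ of $A_0'$ is a chord, then $[c]\neq1$, and $[c]\neq[a]^{\pm1}$ for all $a\in A_0$.
\end{enumerate}
Property \ref{M2} also holds for immersed chords: white faces are disks, so deleting loops from $c$ does not change $[c]$.

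We will show that $A=A'$. {\it Assume for contradiction that $A\neq A'$.} Every circle of $A'$ crosses $A_0$, again because white faces are disks. Hence $A_0\cup A_0'$ contains an arc.

Form $W_0$ from $W$ by removing a half-twist along each shared arc. Near $A_0\cup A_0'$, the surfaces $W$ and $W_0$ agree. By Observation \ref{O:untwist}, the multicurves $\alpha=\alpha(A)$ and $\alpha'=\alpha(A')$ are those that Definition \ref{D:alpha} assigns to $A_0$ and $A_0'$ in $W_0$. We use this description from now on.

Call the points of $\partial A_0$ {\bf $x$-points} and those of $\partial A_0'$ {\bf $y$-points}. A {\bf gap} is an interval of $\partial W_0$ between consecutive such points. Over each gap there is one strand of $\alpha$ and one of $\alpha'$. The strand of $\alpha$ is at height $1$ just before an $x$-point and at height $0$ just after it, and likewise for $\alpha'$ at $y$-points. We may therefore arrange that:
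\begin{itemize}
\item over a gap $[x,y]$, the strand of $\alpha$ lies below that of $\alpha'$;
\item over a gap $[y,x]$, the strand of $\alpha$ lies above that of $\alpha'$;
\item over a gap $[x,x']$ or $[y,y']$, the strands cross once, over the midpoint.
\end{itemize}
In the first two cases, call the vertical segment that joins the strands over the midpoint a {\bf rung}. All other points of $\alpha\cap\alpha'$ lie over $A_0\cap A_0'$.

A component of $\partial W_0$ with no $x$- or $y$-points gives a circle of $\alpha$ and a parallel circle of $\alpha'$. Call these circles, and the corresponding disk of $\Delta$, {\bf shared}. Let $\Delta_0$ be the union of the other disks of $\Delta$, put $n_0=|\Delta_0|\geq1$, and let $\alpha_0'$ be the union of the unshared circles of $\alpha'$.

Remove the circles of $G\cap\Delta$ by surgering $G$ along innermost disks of $\Delta$ and discarding closed components. This does not decrease $\chi(G)$. Next, cap off the $n-n_0$ shared circles of $\partial G$ with parallel copies of the shared disks, push the caps off $S$, and discard the closed components, of which there are at most $n-n_0$. The resulting surface $G_0$ satisfies
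\begin{equation}\label{E:G0}
\partial G_0=\alpha_0',\qquad\chi(G_0)\geq n-(n-n_0)=n_0.
\end{equation}
It meets $\Delta$ only in arcs, all of which lie in $\Delta_0$. Let $m$ be their number.

Let $G_1$ be the part of $G_0$ outside $\nu\Sigma$, and let $\gamma=\partial G_1\subset\wt\Sigma$. A {\bf region} is a component of $\wt\Sigma$ cut along $\gamma$. The multicurve $\gamma$ cuts the two copies of $\Delta_0$ in $\wt\Sigma$ into disks, which we call {\bf black pieces}. If $\beta(X)$ denotes the number of black pieces in the region $X$, then
\begin{equation}\label{E:pieces}
\sum_X\beta(X)=2(n_0+m).
\end{equation}

\subsection{Letters and steps}\label{S:letters}

Cut $\alpha_0'$ at its intersections with $\alpha$ and with the rungs. Each circle of $\alpha_0'$ is cut at least once. We call the resulting arcs {\bf letters}. They are of two kinds:
\begin{itemize}
\item an $\lx$-letter passes over one $x$-point, from the middle of one gap to the middle of the next;
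\item a $\lw$-letter is a lift to $\wt W_0$ of a component of $A_0'\setminus A_0$, extended to the middle of a gap at each end that is a $y$-point.
\end{itemize}
Each end of a letter lies on $\alpha=\partial\Delta$ or is joined to it by a rung. So each letter determines a homotopy class of paths between vertices of $\Gamma$. An $\lx$-letter over an endpoint of $a\in A_0$ has class $[a]^{\pm1}$.

To find the class of a $\lw$-letter, suppose that one of its ends lies on (a lift of) an arc $a\in A_0$. This end divides $a$ into two halves. Let $a^+$ be the half that one enters by following the letter toward that end and turning right, and let $a^-$ be the other half. We do not count the dividing point in either half, so
\begin{equation}\label{E:halves}
i(a^+)+i(a^-)=i(a)-1.
\end{equation}
On reaching the annuli, $\alpha$ always veers right. Hence the pushoff of $a^+$ toward the side of the letter ends next to the strand of $\alpha$ that continues $a^+$. It follows that {\it the class of a $\lw$-letter is the class of the chord obtained by extending its segment of $A_0'$ along a pushoff of $a^+$, at each end that lies on an arc $a\in A_0$}. Using $a^-$ instead of $a^+$ multiplies the class by $[a]^{\pm1}$.

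In particular, the class of any letter is represented by a path that meets $D$ twice.

Now fix a region $X$, and orient $\partial X$ so that $X$ lies on the right. A {\bf contact} of $X$ is an arc of $\partial X$ that lies in a copy of $\Delta_0$, or a point of $\partial X$ at which a rung leaves to the right. Each contact lies on, or is joined by a rung in $X$ to, a black piece of $X$. The contacts divide $\partial X$ into {\bf steps}.

Along a given strand in the annuli, we may assume that $\partial X$ runs in the direction of increasing $u$, so that ``right'' means ``below.'' The only junctions between letters that are not contacts then lie over gaps $[y,x]$, where a $\lw$-letter is followed by an $\lx$-letter. Therefore:

\begin{obs}\label{O:steps}
Each step has the form $\lx$, $\lw$, or $\lw\lx$, so its class is represented by a path that meets $D$ at most four times. Each circle of $\partial X$ has a contact. Every region has $\beta(X)\geq1$.
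\end{obs}

For the last assertion, note that a region without boundary is a component of $\wt\Sigma$, and so contains a copy of each disk of $\Delta_0$.

\subsection{Finding flypes}\label{S:find}

\begin{lemma}\label{L:nontrivial}
Every region $X$ with $\partial X\neq\varnothing$ has a nontrivial step.
\end{lemma}

\begin{proof}
Suppose that all steps of $X$ are trivial. By \ref{M1}, none has the form $\lx$.

We claim that none has the form $\lw$. Otherwise, let $w$ be the underlying segment of $A_0'$. If both ends of $w$ are $y$-points, then $w$ is a trivial chord, contrary to \ref{M3}. If exactly one end lies on an arc $a\in A_0$, then a pushoff $c$ of $a^-\cup w$ has $[c]=[a]^{\pm1}$ and $i(c)=i(a^-)<i(a)$, contrary to \ref{M2}.

In the remaining case, the ends of $w$ lie on arcs $a_1,a_2\in A_0$, possibly equal. The halves $a_1^+$ and $a_2^+$ leave on opposite sides of $w$, since both are right turns. So the paths $a_1^-\cup w\cup a_2^+$ and $a_1^+\cup w\cup a_2^-$ can be pushed off $A\cup w$, giving possibly immersed chords $c_1$ and $c_2$. Because the step is trivial, $[c_1]=[a_1]^{\pm1}$ and $[c_2]=[a_2]^{\pm1}$. But \eqref{E:halves} gives
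\[i(c_1)+i(c_2)=i(a_1)+i(a_2)-2,\]
again contrary to \ref{M2}. This proves the claim.

Thus every step $\sigma$ of $X$ has the form $\lw\lx$. Let $b_\sigma\in A_0$ be the arc over whose endpoint the $\lx$-letter passes. The $\lw$-letter has class $[b_\sigma]^{\pm1}$, and its segment $w$ ends at a $y$-point. By \ref{M3}, $w$ does not begin at a $y$-point, so it begins on some arc $a_\sigma\in A_0$. Applying \ref{M2} to $b_\sigma$ and a pushoff of $a_\sigma^+\cup w$ gives
\begin{equation}\label{E:descent}
i(b_\sigma)\leq i(a_\sigma^+)<i(a_\sigma).
\end{equation}

Choose $\sigma$ to maximize $i(a_\sigma)$. Let $P\subset X$ be the component of $\wt W_0$, cut along $\alpha\cup\alpha'$, that lies to the right of the $\lw$-letter of $\sigma$. Traverse $\partial P$ with $P$ on the right. The side just before this letter lies on $a_\sigma$. That side cannot begin at a point of $\alpha\cap\alpha'$: a $\lw$-letter of $\partial X$ would end there, giving a step of the form $\lw$. So it begins over an endpoint $x$ of $a_\sigma$.

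Choose coordinates so that it begins at $(x,0)$. Then $P$ abuts $(x-\varepsilon,0)$. Over $x-\varepsilon$, the strand of $\alpha$ is near height $1$, above that of $\alpha'$. Hence the $\lx$-letter over $x$ has $X$ directly below it. This letter belongs to a step $\tau$ of $X$ with $b_\tau=a_\sigma$. Now \eqref{E:descent} gives $i(a_\tau)>i(a_\sigma)$, contrary to the choice of $\sigma$.
\end{proof}

Each inessential circle of $\gamma$ bounds a disk in $\wt\Sigma$. When $g=0$, we make this disk unique by requiring it to miss a basepoint chosen off $\gamma$ in each component of $\wt\Sigma$. Call a region {\bf inner} if it lies in one of these disks, and {\bf outer} otherwise. There is one inner region for each inessential circle.

\begin{cor}\label{C:inner}
Every inner region $X$ has $\beta(X)\geq2$.
\end{cor}

\begin{proof}
If $X$ had just one black piece, then each of its steps would close up through this piece to a loop in $X$. Since $X$ lies in a disk, all its steps would be trivial.
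\end{proof}

\subsection{Finding a short compressing curve}\label{S:count}

Filling in the inessential boundary circles of an outer region $X$ gives a component $\overline X$ of $\wt\Sigma$ cut along the essential circles of $\gamma$. Each such component arises from exactly one outer region.

\begin{lemma}\label{L:length}
If $\partial\overline X\neq\varnothing$, then $\ell(\partial\overline X)\leq8\big(\beta(X)-\chi(\overline X)\big)$.
\end{lemma}

\begin{proof}
Place a vertex in each black piece of $X$. Push each step on $\partial\overline X$ slightly into $X$, and extend its ends, alongside the contacts and their rungs, to the corresponding vertices. This gives a graph embedded in $\operatorname{int}\overline X$, with $\beta(X)$ vertices and one edge for each step on $\partial\overline X$.

The graph cuts off a collar of each circle of $\partial\overline X$, and each edge has a collar on exactly one side. For each other face $f$, let $d(f)$ be the number of edges that border $f$. Then the graph has $\sum_fd(f)$ edges, so
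\[\beta(X)-\chi(\overline X)=\sum_f\big(d(f)-\chi(f)\big).\]
If $f$ is a disk with $d(f)=1$, then its term is zero and its step is trivial. Every other face has $d(f)-\chi(f)\geq\frac12d(f)$. Hence at most $2(\beta(X)-\chi(\overline X))$ steps on $\partial\overline X$ are nontrivial. Each circle of $\partial\overline X$ is homotopic to the product of its nontrivial steps, so Observation \ref{O:steps} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:key}]
Let $k_0$ be the number of inessential circles of $\gamma$. Call an essential circle of $\gamma$ {\it compressing} if it bounds a disk component of $G_1$, and let $k_1$ be the number of these. The surface $G_1$ is $G_0$ cut along $m$ arcs, and it has no closed components. So \eqref{E:G0} gives
\[n_0+m\leq\chi(G_1)\leq k_0+k_1.\]
By \eqref{E:pieces} and Corollary \ref{C:inner},
\[\sum_{X\text{ outer}}\beta(X)\leq2(n_0+m)-2k_0\leq2k_1.\]
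Hence some component $Z$ of $\wt\Sigma$ satisfies
\[\sum_{X\subset Z\text{ outer}}\beta(X)\leq2k,\]
where $k$ is the number of compressing circles in $Z$. The left side is positive, so $k\geq1$, and therefore $g\geq1$.

Now sum Lemma \ref{L:length} over the outer regions in $Z$. Each compressing circle is counted twice, and $\sum\chi(\overline X)=2-2g$. Thus
\[2k\,r(D)\leq8(2k+2g-2)\leq16kg,\]
where the last step uses $(k-1)(g-1)\geq0$. This contradicts $r(D)>8g$, so $A=A'$.

Finally, $\partial G=\alpha(A)$ has $n$ components and $\chi(G)\geq n$, so $G$ consists of $n$ disks.
\end{proof}

\subsection{From spanning surfaces to diagrams}\label{S:finish}

In $S^3$ with $\Sigma=S^2$, the inequalities below follow from the signature formula of Gordon--Litherland \cite{gl}; see \cite{greene}. The equality case is close to Kindred's results on definite surfaces \cite{flyping,virtual}.

\begin{theorem}\label{T:span}
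Let $D$ be a reduced, cellular alternating diagram of $L$ with $r(D)>8g$, and let $F$ be any spanning surface for $L$.
\begin{enumerate}[label=(\Alph*)]
\item We have $e_+(F)\leq e_+(B)$ and $e_-(F)\leq e_-(W)$.
\item If $e_+(F)=e_+(B)$ and $M\setminus\Sigma$ is irreducible, then $F$ is isotopic to the black surface of a diagram obtained from $D$ by the moves of Lemma \ref{L:moves}.
\end{enumerate}
\end{theorem}

\begin{proof}
(A) By symmetry, it suffices to treat $e_+$. Adding a positive crosscap to $F$ along $L_i$, that is, taking a boundary sum with a small M\"obius band, lowers $\chi(F)$ by $1$ and raises $s_i(F)$ by $2$. This preserves $e_+(F)$. So we may assume that $s_i(F)\geq s_i(W)$ for all $i$, and then, after an isotopy, that all points of $\partial F\cap\partial W$ are positive.

Remove those circles of $F\cap W$ that bound disks in $W$ by surgering $F$ along innermost disks and discarding closed components. This does not decrease $e_+(F)$. If $e_+(F)>e_+(B)$, then $\chi(F\cap H)>n$ by \eqref{E:cut}, contrary to Proposition \ref{P:key}.

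(B) By (A), both $F$ and $W$ are incompressible, since compressing and discarding any closed component would increase $\chi$ without changing the slopes. Isotope $F$ so that $\partial F$ meets $\partial W$ minimally.

Suppose that a circle of $F\cap W$ bounds a disk in $W$. An innermost such circle also bounds a disk in $F$. Hence there is a disk $E\subset F$ with $E\cap W=\partial E$, and $\partial E$ bounds a disk $E'\subset W$. Since $H$ is irreducible, $E\cup E'$ bounds a ball whose interior misses $W$. Pushing $F$ across this ball reduces the number of circles in $F\cap W$. We may therefore assume that no circle of $F\cap W$ bounds a disk in $W$.

If $s_i(F)\geq s_i(W)$ for all $i$, then Proposition \ref{P:key} applies to $A'=F\cap W$ and $G=F\cap H$, and Observation \ref{O:disks} finishes the proof.

It remains to rule out $s_i(F)<s_i(W)$. After adding crosscaps, and repeating the isotopies above, we may assume that $s_j(F)\geq s_j(W)$ for $j\neq i$ and that $s_i(F)-s_i(W)$ is $-2$ or $-1$. Form $F^+$ by adding one more crosscap along $L_i$. The case already treated applies to $F^+$.

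If the difference is $-2$, then $s_i(F^+)=s_i(W)$. We obtain a cellular diagram with no crossing on $L_i$. This is impossible, because cellular diagrams are connected and have crossings.

If the difference is $-1$, then $\partial F\cap\partial W$ has a single point on $\partial\nu L_i$, which is negative. The crosscap can be added as in a Reidemeister-1 move, so that it adds to $F\cap W$ one arc that is $\partial$-parallel in $W$ and has two positive ends. Cancel one of these ends against the negative point. Then $A'=F^+\cap W$ is isotopic in $W$ to $F\cap W$, and $|\alpha(A')|=n$ by Proposition \ref{P:key}. The multicurve $\partial(F\cap H)$ is obtained from $\alpha(A')$ by replacing the single diagonal over $L_i$ with another arc having the same ends. So it also has $n$ components. But $\chi(F\cap H)=\chi(F^+\cap H)+1=n+1$, a contradiction.
\end{proof}

\begin{theorem}[The flyping theorem in 3-manifolds]\label{T:main}
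Let $D\subset\Sigma$ be a reduced, cellular alternating diagram of a link $L\subset M$, with $M\setminus\Sigma$ irreducible and $r(D)>8g$. Let $D'$ be any alternating diagram of $L$ on any surface $\Sigma'\subset M$.
\begin{enumerate}[label=(\Alph*)]
\item We have $\chi(\Sigma')\leq\chi(\Sigma)$.
\item If $\chi(\Sigma')=\chi(\Sigma)$, then $\Sigma'$ is isotopic to $\Sigma$.
\item If moreover $D'$ is reduced, then $D$ and $D'$ are related by flypes and an isotopy of $(M,L)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B'$ and $W'$ be the checkerboard surfaces of $D'$. By \eqref{E:howie} and Theorem \ref{T:span}(A),
\[\chi(\Sigma')=e_+(B')+e_-(W')\leq e_+(B)+e_-(W)=\chi(\Sigma).\]
If equality holds, then $e_+(B')=e_+(B)$ and $e_-(W')=e_-(W)$. By Theorem \ref{T:span}(B), flypes, twists, and isotopy change $D$ to a diagram $D_1$ with black surface $B'$ and white surface isotopic to $W$. By Observation \ref{O:invariance}, $D_1$ is cellular, has no white-nugatory crossings, and satisfies $r(D_1)>8g$.

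Now exchange the colors, and apply Proposition \ref{P:key} to $D_1$, the arcs $B'\cap W'\subset B'$, and the part of $W'$ outside a neighborhood of $B'$. The hypothesis on Euler characteristic holds by \eqref{E:cut}, since $e_-(W')=e_-(W)$. Together with Observation \ref{O:disks}, this shows that flypes, twists, and isotopy change $D_1$ to $D'$.

All these moves preserve the isotopy class of the projection surface, which proves (B). A twist creates a nugatory crossing, and by Observation \ref{O:invariance} that crossing stays nugatory under all later moves. So if $D'$ is reduced, then no twist was used.
\end{proof}

\begin{cor}\label{C:bundle}
Let $(M,\Sigma)$ be $(S^3,S^2)$, $(\RP^3,\RP^2)$, or the orientable $I$-bundle over a surface $\Sigma$ with $\chi(\Sigma)\leq0$. Two reduced, cellular alternating diagrams on $\Sigma$ represent isotopic links in $M$ if and only if they are related by flypes and isotopy on $\Sigma$.
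\end{cor}

\begin{proof}
In each case $M\setminus\Sigma$ is irreducible and the representativity is infinite. Suppose that the links are isotopic. By Theorem \ref{T:main}, after flypes, one colored diagram is carried to the other by a homeomorphism $h$ of $(M,\Sigma)$ that is isotopic to the identity of $M$.

In the bundle case, $h|_\Sigma$ is homotopic to the identity, hence isotopic to it \cite{ep}. Every homeomorphism of $\RP^2$ is isotopic to the identity. For $S^2$, the only other possibility is that $h$ turns the whole diagram over. This is the effect of a flype whose tangle contains all crossings but one. The converse is clear.
\end{proof}

\begin{rem}
Theorem \ref{T:main} is never vacuous. On any $\Sigma$, the 1-skeleton of a sufficiently fine triangulation is the Tait graph of a reduced, cellular alternating diagram with $r(D)>8g$. Cellularity cannot be dropped: a diagram contained in a disk of $\Sigma\subset\Sigma\times I$ has $r(D)=\infty$, but its link also projects to a sphere.
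\end{rem}

\section{Non-uniqueness at representativity $8g$}\label{S:sharp}

\subsection{Square-tiled surfaces}\label{S:squares}

Let $\Sigma$ be tiled by unit squares, with horizontal sides glued to horizontal sides and vertical sides to vertical sides. Assume that at least four corners meet at each vertex, so that the flat metric is nonpositively curved. Let $\Gamma$ consist of two parallel copies of each side, together with the four segments from the center of each square to its corners. Let $D$ be the alternating diagram with black Tait graph $\Gamma$, and let $L$ be its link in the orientable $I$-bundle $\nu\Sigma$.

The white faces of $D$ are triangles and bigons. Since geodesics in the universal cover are unique, each lifted face has distinct vertices, and no two vertices of the lifted graph are joined by more than two edges. In particular, $D$ is cellular and locally prime.

Form $A'$ from $A$ by deleting one of the two arcs at each horizontal side and adding a third parallel arc at each vertical side. We use the notation of \textsection\textsection\ref{S:setup}--\ref{S:letters}; the description of $\alpha'$ there does not depend on minimality. The shared disks lie at the centers of the squares. The systems $A_0$ and $A_0'$ are disjoint, and $x$-points alternate with $y$-points. So $\gamma=\alpha_0'$ is disjoint from $\alpha$, and it lies in $\wt\Sigma$.

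The letters of $\gamma$ follow vertical and horizontal sides in turn. Consecutive letters meet at a corner of a square, with the vertex alternately on the left and on the right. Thus $\gamma$ is isotopic to the union of the diagonal lines through the midpoints of the sides, all with the same slope, $1$ or $-1$, in oriented coordinates on $\wt\Sigma$. If $\Sigma$ is orientable, these lines project to lines of slope $1$ from one side of $\Sigma$ and of slope $-1$ from the other.

Build $M$ by attaching 2-handles to $\nu\Sigma$ along $\gamma$ and filling any boundary spheres with balls. The complement of $\Sigma$ consists of compression bodies, so it is irreducible.

Every circle of $\alpha(A')$ now bounds a disk in $H$. Remove a half-twist from $W$ along each arc of $A'$. By Observation \ref{O:untwist}, these disks cap off the result to a closed surface $\Sigma'$. On $\Sigma'$, the link $L$ has a cellular alternating diagram $D'$ with white surface $W$ and crossing arcs $A'$. Comparing the numbers of black faces gives
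\begin{equation}\label{E:chi}
\chi(\Sigma')-\chi(\Sigma)=|\gamma|-\#\{\text{vertices of the tiling}\}.
\end{equation}

The surfaces $\Sigma$ and $\Sigma'$ come from untwisting $W_0$ along $A_0$ and along $A_0'$, respectively. So $\Sigma'$ is tiled by the same squares, with the direction of every gluing reversed. Its vertices correspond to the circles of $\gamma$, with one corner for each letter. Symmetrically, the black disks at the vertices of $\Sigma$ are the cores of the 2-handles attached to $\nu\Sigma'$ in $M$.

In each example below, every circle of $\gamma$ has at least four letters, so $D'$ is also locally prime. The lifted black Tait graph of $D'$ has three mutually parallel edges, and that of $D$ does not. By Observation \ref{O:invariance}, {\it $D$ and $D'$ are not related by flypes and isotopy.}

To compute $r(D)$, let $\gamma^*\subset\wt\Sigma$ consist of the lines of the opposite slope through the midpoints of the sides. Each lifted edge of $\Gamma$ crosses $\gamma^*$ at most once, and each nontrivial chord has the class of an edge. Writing $\iota$ for geometric intersection number, we obtain
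\begin{equation}\label{E:lower}
\ell(\eta)\geq2\,\iota(\eta,\gamma^*)\qquad\text{for all circles }\eta\subset\wt\Sigma.
\end{equation}
The complement of $\gamma\cup\gamma^*$ consists of a quadrilateral in each square and a polygon around each vertex, with one edge for each corner. There are no bigons. Hence a circle of $\gamma$ with $p$ letters has $\iota(\cdot,\gamma^*)=p$ and $\ell=2p$.

\subsection{The examples}

We need the following standard description; see \cite[\textsection2]{bv}.

\begin{fact}\label{F:meridians}
Attach one 2-handle to a thickened closed orientable surface along an essential circle $\eta$. If $\eta$ separates or the surface is a torus, then $\eta$ is the only compressing curve up to isotopy. Otherwise, every other compressing curve bounds a one-holed torus that contains $\eta$.
\end{fact}

\begin{example}[Heegaard tori]\label{Ex:torus}
Let $\Sigma=\R^2/\langle(2,2),(2,-2)\rangle$, with the standard tiling. There are eight vertices. On each side of $\Sigma$, $\gamma$ has four parallel circles, each with four letters. Their classes on the two sides are $(2,2)$ and $(2,-2)$, which form a basis of the lattice. So $M=S^3$, $\Sigma$ is a Heegaard torus, and $r(D)=8$. By \eqref{E:chi}, $\Sigma'$ is a torus too. By the symmetry of the construction, it is a Heegaard torus and $r(D')=8$.
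\end{example}

\begin{example}[Every genus]\label{Ex:stair}
Take squares $Q_j$ for $j\in\Z/2g$. By translations, glue the right side of $Q_j$ to the left side of $Q_{1-j}$, and the top of $Q_j$ to the bottom of $Q_{-j}$. Turning through $2\pi$ about a vertex changes $j$ by $\pm2$. So there are two vertices, each with $4g$ corners, and $\Sigma$ has genus $g$.

Crossing a horizontal side and then a vertical side sends $Q_j$ to $Q_{j+1}$. So on each side of $\Sigma$, the multicurve $\gamma$ is a single circle $\eta$ with $4g$ letters. Thus $\chi(\Sigma')=\chi(\Sigma)$ and $\ell(\eta)=8g$.

Let $\delta$ be any other compressing curve on the same side. By Fact \ref{F:meridians}, $g\geq2$, and $\delta$ cobounds a pair of pants $Y$ with the two sides of $\eta$. Put $\delta$ in minimal position with $\gamma^*$, keeping it disjoint from $\eta$. All $4g$ points of $\eta\cap\gamma^*$ have the same sign, so they cut $\gamma^*$ into $4g$ arcs, each joining the two sides of $\eta$.

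The arcs that miss $\delta$ lie in $Y$, so they are mutually parallel. Every arc borders a $4g$-gon on one side, so at most two arcs are mutually parallel. Each remaining arc meets $\delta$ at least twice. By \eqref{E:lower},
\[\ell(\delta)\geq4(4g-2)\geq8g.\]
Therefore $r(D)=8g$.
\end{example}

\begin{example}[One-sided surfaces]\label{Ex:onesided}
Let $Z$ be the tiled surface of Example \ref{Ex:stair}. Map each $Q_j$ to $Q_{j+g}$ by a reflection, exchanging top with bottom if $g$ is odd, and left with right if $g$ is even. This respects the gluings, so it defines an orientation-reversing involution of $Z$.

The involution preserves no square. It preserves no side either: this would require $2j\equiv g\pmod{2g}$ in the first case, and $2j\equiv1-g\pmod{2g}$ in the second. An orientation-reversing involution has no isolated fixed points, so this one is free.

Let $\Sigma$ be the quotient. It has one vertex, $\wt\Sigma=Z$, and $\gamma$ is a single circle. So $\chi(\Sigma')=\chi(\Sigma)$, and $r(D)=8g$ as in Example \ref{Ex:stair}.
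\end{example}

\begin{example}[Both diagrams of large representativity]\label{Ex:even}
Let $g$ be even. Take two vertices $p,q$ and sides $f_j$ from $p$ to $q$, for $j\in\Z/4g$, with $f_j$ horizontal when $j$ is even. For each $j\in\Z/2g$, attach a square $Q_j$ along
\[f_j^{-1}f_{j+1}f_{j+2g}^{-1}f_{j+2g+1}.\]
Around $p$, the side $f_j$ is followed by $f_{j+1}$, and around $q$ it is followed by $f_{j+2g+1}$. Both are cycles of length $4g$, so this is an orientable surface $\Sigma$ of genus $g$.

A circle of $\gamma$ turns at $p$ and $q$ alternately, so it advances the index by $2g+2$ every two letters. Since $g$ is even, $2g+2$ has order $2g$ in $\Z/4g$. Hence $\gamma$ has one circle on each side of $\Sigma$, with $4g$ letters. Modulo $2$, this circle is homologous to the sum of all sides, which is the boundary of the union of the even squares. So it separates, and $r(D)=8g$ by Fact \ref{F:meridians}.

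By \eqref{E:chi}, $\chi(\Sigma')=\chi(\Sigma)$. Reversing the orientations of the odd squares orients $\Sigma'$. The two vertices of $\Sigma$ give one attaching circle on each side of $\Sigma'$. Each has $4g$ letters and separates, for the same reason as before. So $r(D')=8g$ as well.
\end{example}

Examples \ref{Ex:torus}--\ref{Ex:even} prove:

\begin{theorem}\label{T:sharp}
For every $g\geq1$, and for both two-sided and one-sided $\Sigma$, Theorem \ref{T:main}(C) fails for some locally prime $D$ with $r(D)=8g$. If $g=1$ or $g$ is even, one can take $D$ and $D'$ both to be locally prime and cellular, on two-sided surfaces, with $r(D)=r(D')=8g$. For $g=1$ these surfaces can be Heegaard tori in $S^3$.
\end{theorem}

For $g\geq2$, the manifold $M$ in these examples depends on $g$. We do not know whether a smaller bound suffices for $g\geq2$ when $M=S^3$.

\end{document}
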